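\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ev}{ev}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fH}{\mathfrak H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A freezing principle for elliptic systems]{A freezing principle for elliptic systems with complex coefficients and the $L^p$ Dirichlet, regularity and Neumann problems}
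\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a perturbation theorem for elliptic systems with arbitrary bounded measurable coefficients, in which the perturbation need not vanish at the boundary. Let $A(X,z)$ be holomorphic in $z$. Suppose that an $L^p$ boundary value problem, with interior data allowed, is solvable for each constant $z$. Then it is solvable for $A(X,\theta(X))$, with the same $p$, whenever $\theta$ satisfies a small Carleson condition and has small mean oscillation down to the boundary.

For real equations any finite Carleson norm gives the $A_\infty$ property of elliptic measure. Both statements are false if solvability is assumed only for real $z$.

As a corollary, the $L^2$ Dirichlet, regularity and Neumann problems are solvable for Hermitian systems with such coefficients above Lipschitz graphs with arbitrarily large constant.
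\end{abstract}

\maketitle

\section{Introduction}

Which changes in the coefficients of an elliptic operator $\di A\nabla$ leave its boundary value problems solvable? Two answers are classical, and both involve Carleson measures. Let $\Omega=\R^n_+=\{X=(t,x):t>0,\ x\in\R^{n-1}\}$, $n\ge2$, and let $B_X$ be the ball with center $X$ and radius $t/2$. Put
\[
\osc F(X)=\sup_{Y,Z\in B_X}|F(Y)-F(Z)|,\qquad
\|F\|_{\cC}^2=\sup_Q\frac1{|Q|}\int_0^{\ell(Q)}\!\!\int_Q|F|^2\,\frac{dx\,dt}t,
\]
where $Q$ runs over the cubes in $\R^{n-1}$. Write $\|F\|_{\cC_*}$ for the $\cC$ norm of $X\mapsto\sup_{B_X}|F|$.

The first answer is Dahlberg's theorem \cite{Da1}: for real coefficients, $L^p$ solvability of the Dirichlet problem passes from $A^0$ to $A^1$ if $\|A^1-A^0\|_{\cC_*}$ is small. Finite norms were treated in \cite{FKP}, and the regularity and Neumann problems in \cite{KP1}. Here $A^0$ may be arbitrarily rough, but the two matrices must agree at the boundary.

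The second answer is the condition $\|\osc A\|_{\cC}<\infty$. For real equations it implies that elliptic measure is $A_\infty$ \cite{KP2}. When the norm is small, all three problems are solvable for a prescribed $p$ \cite{DPP,DPR}. Now the coefficients may vary along the boundary, but on most Whitney balls they must be nearly constant. Moreover, the results for prescribed $p$ require the domain to have a small Lipschitz constant.

Less is known for complex coefficients and for systems, where there is no elliptic measure. Dindo\v s and Pipher solved the $L^p$ Dirichlet problem for $p$-elliptic equations under a Carleson condition on the gradient of the coefficients, small for the transversal row \cite{DP1}. In \cite{DP2} they proved Dahlberg's theorem for these operators and replaced the gradient by the oscillation. See \cite{DHM} for systems. These results again concern flat or nearly flat boundaries.

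Large Lipschitz constants belong to a separate theory, that of $t$-independent coefficients \cite{JK,DKV,KP1,AAAHK,AAM} and their perturbations in Dahlberg's sense \cite{AA,HMM}. The two theories have been connected only in part. For real equations, \cite{FP} allows a scalar factor that satisfies the gradient Carleson condition, and \cite{U} imposes conditions on $\partial_tA$ alone. Closest to this paper is a recent theorem of Feneuil and Li \cite{FL}. In a chord-arc domain, it transfers solvability of the Poisson--Neumann problem from the Laplacian to a real matrix $A$ when $\|A-I\|_\infty$ and the gradient Carleson norm are small, provided that $(A-I)\nabla G=0$ for the Green function $G$.

We show that a perturbation theory of the second kind exists around operators with no structure at all. It is enough to test constant perturbations, as long as the constants are complex. For a Borel function $\theta$ on $\Omega$ let
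\[
[\theta]=\sup_{x\in\R^{n-1}}\ \sup_{0<s\le t}\ \fint_{|y-x|<t}|\theta(s,y)-\theta(t,x)|\,dy .
\]
This is small if $\theta$ is uniformly close to a constant. It is also small if $\theta$ is the extension by mollification of a function with small BMO norm.

Below, $(R)_p$ and $(N)_p$ are the regularity and Neumann problems for the equation $\di A\nabla u=\di R$, with $R$ in a tent space, and $(P)_p$ is $(R)_p$ with zero boundary datum; see Definition \ref{D:BVP}. Solvability of $(P)_p$ for $A$ implies solvability of the $L^{p'}$ Dirichlet problem for $A^*$, with nontangential and square function estimates (Corollary \ref{C:Dir}).

\begin{theorem}\label{T:main}
Let $1<p<\infty$, let $\cO\subset\C^m$ be open and let $K\subset\cO$ be compact. Let $A_z=A(\cdot,z)$, $z\in\cO$, be a holomorphic family of elliptic systems on $\Omega$ with bounded measurable coefficients. Fix one of the problems $(P)_p$, $(R)_p$, $(N)_p$, and assume that it is solvable for every $A_z$ with the same constant $C_0$.

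Then there are $\eps,C>0$, depending only on $p$, $C_0$, $K$, $\cO$, the dimensions and the ellipticity constants, with the following property. Let $\theta:\Omega\to K$ and put $A_\theta(X)=A(X,\theta(X))$. If
\begin{equation}\label{small}
\|\osc\theta\|_{\cC}+[\theta]+\|A^1-A_\theta\|_{\cC_*}\le\eps,
\end{equation}
then the same problem is solvable for $A^1$ with constant $C$.
\end{theorem}

We assume no symmetry, $p$-ellipticity or De Giorgi--Nash--Moser estimates. Constant functions $\theta$ satisfy \eqref{small}, so the conclusion, taken for all $K$, is equivalent to locally uniform solvability of the frozen problems. Theorem \ref{T:main} joins the two theories described above.

\begin{corollary}\label{C:tind}
Let $A^0(x)$ be a $t$-independent elliptic system that is Hermitian, of block form, or constant. Let $E_1(x),\dots,E_m(x)$ be bounded complex matrices. If $\|\theta\|_\infty+\|\osc\theta\|_{\cC}$ is sufficiently small, then the $L^2$ Dirichlet, regularity and Neumann problems are solvable for
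\[
A^0(x)+\sum_{j=1}^m\theta_j(t,x)E_j(x).
\]
\end{corollary}

For instance, $\theta=\eps\sum_jj^{-2}e^{-\lambda_jt}\cos(\lambda_jx_1)$ with $\lambda_j=2^{j^4}$ is allowed. It has $\|\theta-\theta(0,\cdot)\|_{\cC}=\infty$, so it is not covered by \cite{AA,HMM}.

\begin{corollary}\label{C:Lip}
Let $\phi$ be any Lipschitz function on $\R^{n-1}$, let $A$ be a Hermitian elliptic system on $\{t>\phi(x)\}$, and put $\theta(t,x)=A(t+\phi(x),x)$. There is $\eps>0$, depending only on the dimensions, the ellipticity constants and $\|\nabla\phi\|_\infty$, such that the $L^2$ Dirichlet, regularity and Neumann problems are solvable in this domain whenever $\|\osc\theta\|_{\cC}+[\theta]\le\eps$.
\end{corollary}

As far as we know, the Neumann statement is new in dimensions $n\ge3$ even for a single real equation close to the Laplacian. For real equations there is also a theorem that needs no smallness and no condition on $[\theta]$.

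\begin{theorem}\label{T:large}
Let $A_z$, $z\in\cO$, be a holomorphic family of scalar elliptic equations for which $(P)_p$ is solvable, uniformly in $z$, for some $p\in(1,\infty)$. Suppose that $A_z$ is real for all $z$ in a compact convex set $K\subset\cO$. Let $\theta:\Omega\to K$, let $A^1$ be real and elliptic, and assume that
\[
\|\osc\theta\|_{\cC}+\|A^1-A_\theta\|_{\cC_*}<\infty .
\]
Then the elliptic measure of $\di(A^1)^T\nabla$ belongs to $A_\infty$.
\end{theorem}

For the family of constant matrices, $A(X,z)=z$, this is the theorem of Kenig and Pipher \cite{KP2} for operators without drift. Its conclusion concerns only real operators. Nevertheless the complex values of $z$ cannot be left out of the hypothesis of either theorem.

\begin{theorem}\label{T:sharp}
There is a holomorphic family $A_z$, $|z|<1$, of scalar elliptic equations in $\R^2_+$ with the following properties. For real $z$ the matrix $A_z$ is real and symmetric, and $(R)_2$ and $(N)_2$ are solvable uniformly in $z$. Yet there are real functions $\theta$, with $\|\theta\|_\infty+\|\osc\theta\|_{\cC}$ arbitrarily small, for which the elliptic measure of $A_\theta$ is singular.
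\end{theorem}

Our notion of solvability includes interior data, as do the estimates on which \cite{AA,HMM} rest. For the two corollaries we verify it at $p=2$ only. The theorems of \cite{DP1,DP2,DPR} for flat boundaries need no condition on $[\theta]$, so they are not contained in Theorem \ref{T:main}. We do not consider lower order terms.

The proof freezes coefficients, in the spirit of the VMO theory of \cite{CFL}. We solve the problem for every constant $z$, and then evaluate the gradient and the flux of the solution at $z=\theta(X)$. The two resulting fields are related exactly by $A_\theta$, but they are no longer curl free and divergence free. The error has two parts. One is small in the tent space. The other is also small, but it does not decay at the boundary. We remove it with correctors, whose existence we deduce from solvability alone.

Section 2 fixes the notation. Section 3 estimates the two errors, and Section 4 constructs the correctors. The results stated above are proved in Section 5.

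\section{Basic notions and definitions}

\subsection{Ellipticity}
Solutions take values in $\C^N$, and $A(X)$ is a linear map of $\C^{nN}$. We call $A$ elliptic if it is measurable and, for some $\lambda,\Lambda>0$,
\begin{equation}\label{ell}
\re\langle A(X)\xi,\xi\rangle\ge\lambda|\xi|^2,\qquad|A(X)\xi|\le\Lambda|\xi| .
\end{equation}
A holomorphic family is a function $A(X,z)$ that is measurable in $X$, holomorphic in $z$, and satisfies \eqref{ell} with fixed constants. By Cauchy's estimates, $z\mapsto A_z$ is then holomorphic with values in $L^\infty$ and Lipschitz on compact sets.

\subsection{Nontangential maximal and square functions}
Throughout, $1<p<\infty$, and functions may take values in a separable Hilbert space. Let $\Gamma(x)=\{(t,y):|y-x|<t\}$ and
\[
F^\sharp(X)=\Big(\fint_{B_X}|F|^2\Big)^{1/2},\quad
\tilde NF(x)=\sup_{\Gamma(x)}F^\sharp,\quad
\mathscr AF(x)=\Big(\int_{\Gamma(x)}|F|^2\frac{dX}{t^n}\Big)^{1/2}.
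\]
Put $\|F\|_{\cN^p}=\|\tilde NF\|_p$ and $\|F\|_{\cT^p}=\|\mathscr AF\|_p$. A subscript $*$ on a norm means, as before, that it is applied to $\sup_{B_X}|F|$. Enlarging the cones or the Whitney balls gives equivalent norms. We have $\|F\|_{\cN^p}\lesssim\|F\|_{\cT^p}\approx\|F^\sharp\|_{\cT^p}$. The dual of $\cT^p$ under the pairing of $L^2(dX/t)$ is $\cT^{p'}$ \cite{CMS}. We also set
\[
\|h\|_{\cH^p}=\|h\|_{\cN^p_*}+\|t\nabla h\|_{\cT^p_*}.
\]

Let $M$ be the Hardy--Littlewood maximal operator on $\R^{n-1}$, and let $M_rf=(M|f|^r)^{1/r}$. Fix an even function $\varphi\ge0$ in $C_0^\infty(\{|y|<1\})$ with integral one, and put
\[
P_tb(x)=\int\varphi(y)\,b(x+ty)\,dy,\qquad\Psi_tb(x)=\int\varphi(y)\,y\otimes b(x+ty)\,dy .
\]
Then $\partial_tP_tb=\di_x\Psi_tb$. If $Z_t$ is one of $\Psi_t$, $t\nabla P_t$, $t\nabla\Psi_t$, Littlewood--Paley theory gives
\begin{equation}\label{LP}
\|P_tb\|_{\cN^p_*}+\|Z_tb\|_{\cT^p_*}\lesssim\|b\|_p,\qquad\|Z_tb\|_{\cC_*}\lesssim\|b\|_{\rm BMO}.
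\end{equation}

For a dyadic cube $Q$ let $W_Q=(\ell(Q)/4,2\ell(Q))\times2Q$. Fix a smooth partition of unity $\eta_Q\ge0$ subordinate to these sets, with $|\nabla\eta_Q|\lesssim\ell(Q)^{-1}$ and $\int\eta_Q\approx\ell(Q)^n$. We shall need the dyadic inequality
\begin{equation}\label{LPd}
\Big\|\Big(\sum_Q1_Q\sup_{W_Q}\Big|P_tb-\fint_Qb\Big|^2\Big)^{1/2}\Big\|_p\lesssim\|b\|_p .
\end{equation}
By \eqref{LP}, it suffices to prove it with $\fint_Q(P_{\ell(Q)}b-b)$ inside the modulus. Let $g_s(x)=\sup_{|y-x|<s/2}|\Psi_sb(y)|$ and $1<r<\min(2,p)$. The divergence theorem, and H\"older's inequality on the $s$-neighborhood of $\partial Q$, give for $x\in Q$
\[
\Big|\fint_Q(P_{\ell(Q)}b-b)\Big|\lesssim\frac1{|Q|}\int_0^{\ell(Q)}\!\!\int_{\partial Q}|\Psi_sb|\,ds
\lesssim\int_0^{\ell(Q)}\Big(\frac s{\ell(Q)}\Big)^{1/r'}M_rg_s(x)\frac{ds}s .
\]
Schur's test and the Fefferman--Stein maximal inequality now yield \eqref{LPd}.

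\subsection{Carleson measures}
Carleson's inequality for tent spaces \cite{CMS,CV} gives
\begin{equation}\label{prod}
\|FG\|_{\cT^p}\lesssim\|F\|_{\cC_*}\|G\|_{\cN^p},\qquad
\|FG\|_{\cT^p}\lesssim\|F\|_{\cC}\|G\|_{\cN^p_*}.
\end{equation}
The same holds with a star on all three norms. Also $\|F\|_\infty\lesssim\|F\|_{\cC_*}$.

By a chain of Whitney balls, the oscillation of $\theta$ on a Whitney region is bounded by the $L^2$ mean of $\osc\theta$ on a larger one. Hence, if $\tilde\theta(X)$ is a smooth average of $\theta$ over $B_X$, as in \cite{DPP,DP2}, then
\begin{equation}\label{moll}
\|\theta-\tilde\theta\|_{\cC_*}+\|t\nabla\tilde\theta\|_{\cC_*}+\|t^2\nabla^2\tilde\theta\|_{\cC_*}\lesssim\|\osc\theta\|_{\cC}.
\end{equation}

\subsection{Closed forms and pullbacks}
We identify $\nabla u$ with the $1$-form $du$, and a flux $D$ with the $(n-1)$-form $\iota_D(dt\wedge dx)$, where $\iota$ is contraction. The latter is closed exactly when $\di D=0$. A form is \emph{tangential} if it has no $dt$ component. Thus tangential $(n-1)$-forms correspond to multiples of the vertical vector $e_0$.

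A closed form that is integrable on bounded subsets of $\Omega$ has a \emph{trace}. This is its pullback to $\partial\Omega$, defined as a distribution by Stokes' formula. The trace of $du$ is the tangential gradient of the boundary value of $u$, and the trace of $D$ is its normal component. If $\kappa/t$ and $d\kappa$ are integrable on bounded sets, then $d\kappa$ has trace zero, as one sees by cutting $\kappa$ off near $t=0$.

The next lemma uses an averaged Poincar\'e homotopy; compare \cite{IL}. Put $\Psi'_tb(x)=\int\varphi(y)\,\iota_yb(x+ty)\,dy$, which is a contraction of $\Psi_tb$.

\begin{lemma}\label{L:dec}
Let $\omega\in\cN^p\cap L^2(\Omega)$ be a closed form of degree $1$ or $n-1$. Its trace $b$ is a function with $|b|\lesssim\tilde N\omega$, and
\[
\omega=\bar\omega+d\kappa,\qquad\bar\omega=P_tb+dt\wedge\Psi'_tb,
\]
where
\begin{equation}\label{kap}
(\kappa/t)^\sharp(t,x)\lesssim\fint_{|y-x|<Ct}\tilde N\omega\,dy,\qquad\|\kappa/t\|_2+\|\bar\omega\|_2\lesssim\|\omega\|_2 .
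\end{equation}
In particular $\|\kappa/t\|_{\cN^p}\lesssim\|\omega\|_{\cN^p}$. If $\omega=dw$ and $w$ vanishes on $\partial\Omega$, then $\kappa=w$.
\end{lemma}

\begin{proof}
For $0\le s\le1$ and $|y|<1$ let $\Phi_{s,y}(t,x)=(st,x+(1-s)ty)$, and define
\[
\kappa=t\int\varphi(y)\int_0^1\Phi_{s,y}^*\big(\iota_{(1,-y)}\omega\big)\,ds\,dy .
\]
Then $|\kappa|/t\lesssim\iint|\omega\circ\Phi_{s,y}|\,ds\,dy$. Since $\|\omega\circ\Phi_{s,y}\|_2=s^{-1/2}\|\omega\|_2$, we get $\|\kappa/t\|_2\lesssim\|\omega\|_2$. The range $s<1/2$ contributes at most a constant times the mean of $|\omega|$ over $(0,t)\times B(x,t)$. For $s\ge1/2$ the map $\Phi_{s,y}$ has bounded distortion and sends $B_X$ into a fixed Whitney region around $X$. Minkowski's inequality then gives the first bound in \eqref{kap}.

The map $\Phi_{1,y}$ is the identity, and $\Phi_{0,y}^*\omega=b(x+ty)+dt\wedge\iota_yb(x+ty)$. So if $\omega$ is smooth up to the boundary, the decomposition is the homotopy formula, averaged in $y$.

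In general let $\omega_\delta(X)$ be a smooth average of $\omega$ over $B(X+\delta e_0,\delta/2)$. These forms are closed and smooth up to the boundary, and they converge to $\omega$ in $L^2$. Also $|\omega_\delta(0,\cdot)|\lesssim\tilde N\omega$. Hence their traces converge to $b$ weakly in $L^p$, we have $|b|\lesssim\tilde N\omega$, and the decomposition passes to the limit.

By Stokes' formula, $|\bar\omega(t,x)|$ is at most a constant times the mean of $|\omega|$ over $(0,t)\times B(x,t)$. The maximal theorem in $\R^n$ gives $\|\bar\omega\|_2\lesssim\|\omega\|_2$. Finally, for $\omega=dw$ the formula for $\kappa$ reads $\kappa=w-P_t(w|_{\partial\Omega})$.
\end{proof}

\subsection{The $L^p$ boundary value problems}
Let $R\in L^2(\Omega)$. An \emph{energy solution} is a weak solution of $\di A\nabla u=\di R$ with $\nabla u\in L^2(\Omega)$. We denote the traces of $\nabla u$ and of the flux $D=A\nabla u-R$ by $\nabla_Tu$ and $\partial_\nu u$.

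\begin{definition}\label{D:BVP}
The problem $(R)_p$ is solvable with constant $C$ if every energy solution satisfies
\[
\|\nabla u\|_{\cN^p}\le C\big(\|\nabla_Tu\|_p+\|R\|_{\cT^p}\big).
\]
For $(N)_p$, replace $\nabla_Tu$ by $\partial_\nu u$. For $(P)_p$, require the estimate only when $\nabla_Tu=0$. The $L^p$ Dirichlet problem is solvable if the energy solutions with $R=0$ and boundary values $f\in C_0^\infty$ satisfy $\|u\|_{\cN^p}+\|t\nabla u\|_{\cT^p}\le C\|f\|_p$.
\end{definition}

Above a Lipschitz graph these notions are defined through the map $(t,x)\mapsto(t+\phi(x),x)$.

We treat the first three problems together. Consider pairs $U=(\nabla u,D)$ of closed forms in $L^2$, and let $\bA$ be the pointwise linear map $\bA(E,D)=AE-D$. One component of $U$ is \emph{prescribed}: the first for $(P)_p$ and $(R)_p$, the second for $(N)_p$. The other is \emph{free}. Let $\cV$ be the space of closed pairs in $L^2$ whose prescribed component has trace zero. By the Lax--Milgram lemma, $\bA:\cV\to L^2$ has a bounded inverse $\cG$. Solvability of the problem in question implies
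\begin{equation}\label{G}
\|\cG R\|_{\cN^p}\lesssim\|R\|_{\cT^p},\qquad R\in L^2 .
\end{equation}
Finally, let $\Xi$ be the finite-dimensional space of constant pairs whose prescribed component is zero and whose free component is tangential. The trace of an element of $\cV\cap\cN^p$ is a $\Xi$-valued function.

\section{Estimates for the product of a closed form and a Carleson function}

In this section $\fH$ is a Hilbert space, $\omega$ has coefficients in $\fH$, and $a$ takes values in the dual $\fH^*$. Thus $a\omega$ is an ordinary form. We measure how far it is from being closed.

\begin{lemma}\label{L:mod}
Let $a$ be smooth, with $|a|\le1$ and
\[
\|t\nabla a\|_{\cC_*}+\|t^2\nabla^2a\|_{\cC_*}+[a]\le\eps\le1 .
\]
Let $\omega$ be as in Lemma \ref{L:dec}. Then $a\omega=\tilde\omega+\rho+h$, where $\tilde\omega$ is closed, $h$ is tangential, and for some $c=c(p)\in(0,1)$
\[
\|\rho\|_{\cT^p}+\|h\|_{\cH^p}\lesssim\eps^c\|\omega\|_{\cN^p},\qquad\|\rho\|_2+\|h\|_2\lesssim\eps\|\omega\|_2 .
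\]
If $\omega$ has trace zero, then $h=0$ and $\tilde\omega$ has trace zero.
\end{lemma}

\begin{proof}
Write $\omega=\bar\omega+d\kappa$ as in Lemma \ref{L:dec}, and put $\rho=-da\wedge\kappa$. Then $a\,d\kappa=d(a\kappa)+\rho$, and $d(a\kappa)$ has trace zero. Both bounds for $\rho$ follow from \eqref{kap} and \eqref{prod}.

Since $\bar\omega$ is closed, $\partial_tP_tb=d_x\Psi'_tb$, and the $dt$ component of $d(a\bar\omega)=da\wedge\bar\omega$ is
\begin{equation}\label{g}
g=\partial_ta\,P_tb-d_xa\wedge\Psi'_tb=\partial_t(aP_tb)-d_x(a\Psi'_tb).
\end{equation}
As $t|g|+t^2|\nabla g|\lesssim t^{-(n-1)/p}\|b\|_p$, we may define
\[
h(t,x)=-\int_t^\infty g(s,x)\,ds .
\]
The form $d(a\bar\omega-h)$ is closed and has no $dt$ component, so it is independent of $t$. It tends to zero as $t\to\infty$, so it vanishes. Thus $\tilde\omega=a\bar\omega-h+d(a\kappa)$ is closed, and the last assertion of the lemma is clear. It remains to estimate $h$.

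Since $|g|\lesssim\eps|\bar\omega|/t$, Hardy's inequality gives $\|h\|_2\lesssim\eps\|\omega\|_2$. By \eqref{prod} and \eqref{LP}, the functions $tg$ and $G=t^2\nabla_xg$ have $\cT^p_*$ norm $\lesssim\eps\|b\|_p$. Now
\[
t\partial_th=tg,\qquad t\nabla_xh(t,x)=-\int_1^\infty G(\sigma t,x)\,\sigma^{-2}\,d\sigma .
\]
For $\sigma\ge1$ the map $(t,x)\mapsto(\sigma t,x)$ sends $B_{(t,x)}$ into $B_{(\sigma t,x)}$ and each cone into itself. So $\|G(\sigma\cdot,\cdot)\|_{\cT^p_*}\lesssim\|G\|_{\cT^p_*}$, and therefore
\begin{equation}\label{Sh}
\|t\nabla h\|_{\cT^p_*}\lesssim\eps\|b\|_p .
\end{equation}
In particular, $H(x)=\sup_{|y-x|<Ct}t|\nabla h(t,y)|$ satisfies $\|H\|_p\lesssim\eps\|b\|_p$. Writing $h(t)=h(t,\cdot)$, we have
\begin{equation}\label{Ph}
|h(t,y)-P_th(t)(x)|\lesssim H(x)\qquad\text{for }|y-x|<Ct .
\end{equation}

We claim next that
\begin{equation}\label{slice}
\sup_{\tau>0}\|h(\tau)\|_p\lesssim\eps\|b\|_p .
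\end{equation}
By \eqref{Ph} it suffices to bound $P_\tau h(\tau)$. Let $\psi\in C_0^\infty$ with $\|\psi\|_{p'}=1$, and let $(\cdot,\cdot)$ be the pairing on $\R^{n-1}$. Then
\[
(P_\tau h(\tau),\psi)=-\int_\tau^\infty(h,\di_x\Psi_s\psi)\,ds-\int_\tau^\infty(g,P_s\psi)\,ds .
\]
After an integration by parts in $x$, the first integral is $O(\eps\|b\|_p)$ by \eqref{Sh}, \eqref{LP} and duality. The part of the second that contains $d_xa\wedge\Psi'_sb$ is at most a constant times
\[
\int_\Omega|s\nabla a|\,|P_s\psi|\,|\Psi_sb|\,\frac{dx\,ds}s\lesssim\eps\|b\|_p ,
\]
by \eqref{prod}. We are left with $\int_\tau^\infty(\partial_sa\,P_sb,P_s\psi)\,ds$. This is the first place where we use $[a]$.

The function $a(\tau)$ has BMO norm $\lesssim\eps$: use $[a]$ on balls of radius at least $\tau$, and the gradient bound on smaller balls. Write $a(s)=P_sa(\tau)+e(s)$. Then $|e|\lesssim\eps$ for $s\ge\tau$, and by \eqref{LP}
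\[
\|\Psi_sa(\tau)\|_{\cC}+\|s\nabla e\|_{\cC}\lesssim\eps .
\]
In the term containing $\partial_sP_sa(\tau)=\di_x\Psi_sa(\tau)$ we integrate by parts in $x$. In the term containing $\partial_se$ we integrate by parts in $s$, use $\partial_sP_s=\di_x\Psi_s$, and then integrate by parts in $x$. This produces the boundary term $(e(\tau)P_\tau b,P_\tau\psi)=O(\eps\|b\|_p)$. The other terms are bounded by the integrals over $s>\tau$, with respect to $dx\,ds/s$, of
\[
\big(|\Psi_sa(\tau)|+|s\nabla e|\big)\big(|Z_sb|\,|P_s\psi|+|P_sb|\,|Z_s\psi|\big)
\quad\text{and}\quad|e|\,|Z_sb|\,|Z_s\psi|,
\]
where each $Z_s$ is $\Psi_s$ or $s\nabla P_s$. These integrals are $O(\eps\|b\|_p)$ by \eqref{prod}, \eqref{LP} and duality. This proves \eqref{slice}.

Now fix $(t,x)$ with $t>\tau$. Subtracting a constant from $a$ does not change $g$, so we may use the last expression in \eqref{g} with $a-a(t,x)$ in place of $a$. Integrate it over $\tau<s<t$, apply $P_t$, and move $d_x$ onto the kernel of $P_t$. For a fixed $r\in(1,p)$ we obtain
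\begin{align*}
|P_t(h(t)-h(\tau))(x)|&\lesssim\sup_{s\le t}\fint_{|y-x|<t}|a(s,y)-a(t,x)|\,Mb(y)\,dy\\
&\lesssim\eps^{1/r'}M_r(Mb)(x),
\end{align*}
by H\"older's inequality, $|a|\le1$ and $[a]\le\eps$. Together with \eqref{Ph} this gives
\[
\sup_{t>\tau,\ |y-x|<Ct}|h(t,y)|\lesssim H(x)+M(h(\tau))(x)+\eps^{1/r'}M_r(Mb)(x).
\]
Take $L^p$ norms, use \eqref{slice}, and let $\tau\to0$. Since $\|b\|_p\lesssim\|\omega\|_{\cN^p}$, the lemma follows with $c=1/r'$.
\end{proof}

\section{Correctors and bounds for the nontangential maximal function}

The error $h$ in Lemma \ref{L:mod} need not belong to $\cT^p$, so \eqref{G} does not apply to it. We now show that \eqref{G} improves itself to cover such terms.

\begin{proposition}\label{P:bil}
Let $A$ be any elliptic system for which \eqref{G} holds. Then
\[
\|\cG(\bA h)\|_{\cN^p}\le C\|h\|_{\cH^p}
\]
for all $\Xi$-valued $h\in L^2(\Omega)$. The constant depends only on $n,N,p,\lambda,\Lambda$ and the constant in \eqref{G}.
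\end{proposition}

For Dirichlet conditions this is a dual form of Dahlberg's bilinear estimate, proved for harmonic functions in \cite{Da2} and for a class of $t$-independent operators in \cite{H}. We derive it from the next lemma. The two components of the form $\kappa$ constructed there play the roles of the corrector and the flux corrector in homogenization \cite{Sh}. The stopping time argument is modeled on the solution of the Kato problem \cite{AHLMT}.

\begin{lemma}\label{L:cor}
Let $\bB(X)$ be uniformly bounded linear maps, measurable in $X$, and let $\mathfrak l$ be a bounded real linear functional. Suppose that for each dyadic cube $S$ we are given a closed pair $U_S\in L^2$, possibly Hilbert space valued. Let $b_S$ and $\kappa_S$ be its trace and its potential from Lemma \ref{L:dec}. Assume that
\[
\|U_S\|_{\cN^p}+\|1_{(0,2\ell(S))\times2S}\,\bB U_S\|_{\cT^p_*}\le C_1|S|^{1/p},\qquad\mathfrak l\Big(\fint_Sb_S\Big)\ge c_1>0 .
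\]
Then, for any $L>0$, we can choose dyadic cubes $S(Q)\supset Q$ so that
\[
b=\sum_Q\eta_Q\fint_Qb_{S(Q)},\qquad\kappa=\sum_Q\eta_Q\,\kappa_{S(Q)}
\]
satisfy the following in the strip $0<t<L$, with $C$ independent of $L$:
\begin{gather*}
\mathfrak l(b)\ge c_1/2,\qquad|b|+(\kappa/t)^\sharp+(d\kappa)^\sharp\le C,\\
\|t\nabla b\|_{\cC_*}+\|\bB(b+d\kappa)\|_{\cC}\le C .
\end{gather*}
\end{lemma}

\begin{proof}
For dyadic $Q\subset S$ put
\begin{align*}
\beta_S(Q)&=\sup_{W_Q}\Big(\Big|P_tb_S-\fint_Qb_S\Big|+|\Psi_tb_S|+|\bB U_S|\Big),\\
m_S(Q)&=\fint_{CQ}\tilde NU_S+\Big(\sum_{Q\subset Q'\subset S}\beta_S(Q')^2\Big)^{1/2}.
\end{align*}
By \eqref{LP}, \eqref{LPd} and the maximal theorem, $\|\sup_Qm_S(Q)1_Q\|_p\lesssim|S|^{1/p}$.

Stop at the maximal cubes $Q\subset S$ for which $\mathfrak l(\fint_Qb_S)<c_1/2$ or $m_S(Q)>M_0$. Let $E$ be the union of the stopping cubes of the first kind. Then
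\[
c_1|S|\le\tfrac12c_1|S|+C|S\setminus E|^{1/p'}|S|^{1/p}.
\]
So $|S\setminus E|\ge2c_2|S|$, with $c_2>0$ independent of $M_0$. The other stopping cubes have total measure at most $CM_0^{-p}|S|$, which is at most $c_2|S|$ if $M_0$ is large. Hence the stopping cubes cover at most the fraction $1-c_2$ of $S$.

Start from all dyadic cubes of one side length much larger than $L$, and repeat the construction in each stopping cube. The family $\mathcal F$ of initial and stopping cubes satisfies the packing condition $\sum_{S\in\mathcal F,\,S\subset Q_0}|S|\lesssim|Q_0|$. Let $S(Q)$ be the smallest member of $\mathcal F$ containing $Q$, and put
\[
b_Q=\fint_Qb_{S(Q)},\qquad\beta_Q=\beta_{S(Q)}(Q).
\]
Then $\mathfrak l(b_Q)\ge c_1/2$ and $m_{S(Q)}(Q)\le M_0$. By Lemma \ref{L:dec}, $|b_Q|$ is bounded, and so are the $L^2$ means over $W_Q$ of $\kappa_{S(Q)}/t$ and $d\kappa_{S(Q)}$. This proves the first line of the conclusion. Moreover
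\begin{equation}\label{beta}
\sum_{Q\subset Q_0}\beta_Q^2|Q|\le M_0^2\Big(|Q_0|+\sum_{S\in\mathcal F,\,S\subset Q_0}|S|\Big)\lesssim|Q_0| .
\end{equation}

Write $Q\sim Q'$ if $W_Q$ meets $W_{Q'}$, and call $Q$ good if $S(Q')=S(Q)$ whenever $Q'\sim Q$. If $Q$ is good, then $|b_Q-b_{Q'}|\le\beta_Q+\beta_{Q'}$ for $Q'\sim Q$. Also, on $W_Q$ we have $\kappa=\kappa_{S(Q)}$ and $U_{S(Q)}=b_Q+d\kappa+O(\beta_Q)$. Therefore
\[
t|\nabla b|+|\bB(b+d\kappa)|\lesssim\sum_{Q'\sim Q}\beta_{Q'}\qquad\text{on }W_Q .
\]
If $Q$ is not good, $t\nabla b$ is still bounded on $W_Q$, and $\bB(b+d\kappa)$ has bounded $L^2$ mean there. In view of \eqref{beta}, it remains to see that the cubes that are not good satisfy the packing condition.

If $Q\sim Q'$ and $S(Q)\ne S(Q')$, then some $S\in\mathcal F$ contains exactly one of $Q,Q'$. Thus $\ell(Q)\lesssim\ell(S)$, and $Q$ lies within $C\ell(Q)$ of $\partial S$. For a given $S$, the measures of such cubes add up to $O(|S|)$. Now consider only $Q\subset Q_0$. The relevant cubes $S$ with $\ell(S)\le\ell(Q_0)$ lie in $CQ_0$, and they contribute $O(|Q_0|)$ by packing. If $\ell(S)>\ell(Q_0)$, then $\partial S$ misses the interior of $Q_0$, so $Q$ lies within $C\ell(Q)$ of $\partial Q_0$. These cubes also contribute $O(|Q_0|)$.
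\end{proof}

\begin{proof}[Proof of Proposition \ref{P:bil}]
We first construct test solutions. Fix a unit vector $\xi\in\Xi$ and a dyadic cube $S$ of side $\ell$. Write $\xi=d\alpha$, where $\alpha$ has affine coefficients that vanish at the center of $S$. Let $\zeta$ be a standard cutoff, equal to one on $[0,\ell]\times S$ and supported in $[0,2\ell)\times2S$. Then $U^0=d(\zeta\alpha)$ is bounded, belongs to $\cV$, and has trace $\xi$ on $S$. For small $\delta>0$ put
\[
R_S=1_{t>\delta\ell}\,\bA U^0,\qquad U_S=\cG R_S .
\]
By \eqref{G} and the $L^2$ boundedness of $\cG$,
\[
\|U_S\|_{\cN^p}+\|R_S\|_{\cT^p_*}\lesssim|\log\delta|^{1/2}|S|^{1/p},\qquad\|U_S-U^0\|_2\lesssim(\delta\ell^n)^{1/2}.
\]

Take $\chi\in C_0^\infty(S)$, $0\le\chi\le1$, equal to one at distance $\ge\delta^{1/4}\ell$ from $\partial S$, with $|\nabla\chi|\lesssim\delta^{-1/4}\ell^{-1}$. Stokes' formula and the second bound give $|\int\chi(b_S-\xi)|\lesssim\delta^{1/4}|S|$. H\"older's inequality and the first bound give
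\[
\Big|\int_S(1-\chi)(b_S-\xi)\Big|\lesssim\delta^{1/(4p')}|\log\delta|^{1/2}|S| .
\]
Fix $\delta$ so small that $|\fint_Sb_S-\xi|\le1/2$. Then Lemma \ref{L:cor} applies with $\bB=\bA$, $\mathfrak l=\re\langle\cdot,\xi\rangle$ and $c_1=1/2$. It yields $\kappa^\xi$ and a $\Xi$-valued $b^\xi$ with $\re\langle b^\xi,\xi\rangle\ge1/4$ and $|b^\xi|\le C_2$, uniformly in $\xi$.

Choose a finite set $\{\xi_j\}$ that is $(8C_2)^{-1}$-dense in the unit sphere of $\Xi$, and write $b^j,\kappa^j$ for the corresponding functions. Every unit vector $\xi$ satisfies $|\langle\xi,b^j\rangle|\ge1/8$ for some $j$. Hence the self-adjoint operator
\[
T(X)\xi=\sum_j\langle\xi,b^j(X)\rangle\,b^j(X)
\]
on $\Xi$ satisfies $T\ge1/64$ throughout the strip.

Suppose that $h$ has compact support in $\Omega$, and take $L$ large. Put $h_j=\langle T^{-1}h,b^j\rangle$. Then $h=\sum_jh_jb^j$, and $\|h_j\|_{\cH^p}\lesssim\|h\|_{\cH^p}$ by \eqref{prod}. The pair $V=\sum_jd(h_j\kappa^j)$ is closed and compactly supported, so it lies in $\cV$. Also
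\[
\bA(h+V)=\sum_jh_j\,\bA(b^j+d\kappa^j)+\sum_j\bA(dh_j\wedge\kappa^j)=:R .
\]
By Lemma \ref{L:cor} and \eqref{prod}, $\|V\|_{\cN^p}+\|R\|_{\cT^p}\lesssim\|h\|_{\cH^p}$. Since $\cG(\bA h)=\cG R-V$, the proposition follows from \eqref{G} in this case.

For general $h$, take standard cutoffs $\zeta_k\in C_0^\infty(\Omega)$ with $0\le\zeta_k\le1$, $\zeta_k\to1$ and $\|t\nabla\zeta_k\|_{\cC_*}\lesssim1$. Then $\|\zeta_kh\|_{\cH^p}\lesssim\|h\|_{\cH^p}$, and $\cG(\bA\zeta_kh)\to\cG(\bA h)$ in $L^2$. Fatou's lemma finishes the proof.
\end{proof}

\begin{corollary}\label{C:Dir}
If $(P)_p$ is solvable for $A$, then the $L^{p'}$ Dirichlet problem is solvable for $A^*$.
\end{corollary}

\begin{proof}
Let $v$ be the energy solution for $A^*$ with datum $f\in C_0^\infty$. Given $F\in L^2$, write $\cG F=(\nabla w,D)$, and let $b$ be the trace of $D$. Since $F=A\nabla w-D$ and $w$ may be taken to vanish on $\partial\Omega$,
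\[
\int_\Omega\langle F,\nabla v\rangle=-\int_\Omega\langle D,\nabla v\rangle=\int_{\partial\Omega}\langle b,f\rangle .
\]
By \eqref{G}, Proposition \ref{P:bil} and Lemma \ref{L:dec}, for $R,h\in L^2$ we get
\begin{equation}\label{dual}
\Big|\int_\Omega\langle R+he_0,\nabla v\rangle\Big|\lesssim\big(\|R\|_{\cT^p}+\|h\|_{\cH^p}\big)\|f\|_{p'} .
\end{equation}
Taking $h=0$ gives $\|t\nabla v\|_{\cT^{p'}}\lesssim\|f\|_{p'}$.

Let $v_Q=\int v\eta_Q/\int\eta_Q$. By Poincar\'e's inequality it remains to bound $\sup_Q|v_Q|1_Q$ in $L^{p'}$. By linearization it suffices to bound finite sums $\sum_Q\langle\int_{E_Q}\psi,v_Q\rangle$, where the sets $E_Q\subset Q$ are disjoint and $\|\psi\|_p=1$. Put
\[
h(t,x)=\sum_Q\frac{\int_{E_Q}\psi}{\int\eta_Q}\int_t^\infty\eta_Q(s,x)\,ds .
\]
The sum in question equals
\[
-\int_\Omega\langle\partial_th,v\rangle=\int_\Omega\langle h,\partial_tv\rangle+\int_{\partial\Omega}\langle h(0),f\rangle .
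\]
The function $|h(0)|$, and both functionals in the definition of $\|h\|_{\cH^p}$, are at most $C\sum_Q1_{CQ}|Q|^{-1}\int_{E_Q}|\psi|$. The integral of this function against any $g\ge0$ is at most $C\int|\psi|\,Mg$, so its $L^p$ norm is bounded. Now apply \eqref{dual}.
\end{proof}

\section{Proofs of the main results}

We regard a holomorphic family of forms as one Hilbert space valued form. Choose open sets $K\subset\cO_1\Subset\cO_2\Subset\cO$, and let $\fH$ be the space of square integrable holomorphic functions on $\cO_1$. The evaluation functionals $\ev_z\in\fH^*$ depend smoothly on $z\in\cO_1$.

A holomorphic map $V:\cO\to\cV$ has a representative $V(X,z)$ that is holomorphic in $z$ for almost every $X$. It defines a closed pair $\mathbf V(X)=V(X,\cdot)$ with coefficients in $\fH$, whose prescribed component has trace zero. By the mean value property, $|\mathbf V(X)|\lesssim\int_{\cO_2}|V(X,z)|\,dz$. Minkowski's inequality gives
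\begin{equation}\label{Berg}
\|\mathbf V\|_{\cN^p}\lesssim\sup_z\|V(z)\|_{\cN^p},\qquad\|\mathbf V\|_2\lesssim\sup_z\|V(z)\|_2 .
\end{equation}
We write $\bA_z,\bA_\theta,\bA^1$ for the maps associated with $A_z,A_\theta,A^1$, and $\cG_z,\cG^1$ for the corresponding inverses. The operator $\cG_z:L^2\to\cV$ is holomorphic in $z$.

\begin{proof}[Proof of Theorem \ref{T:main}]
For small $\eps$ the matrix $A^1$ is elliptic. By \eqref{moll} we may replace $\theta$ by $\tilde\theta$, which takes values in a fixed compact neighborhood of $K$ in $\cO_1$. After this change, $\mathbb E=\bA^1-\bA_\theta$ satisfies $\|\mathbb E\|_{\cC_*}\lesssim\eps$. A fixed multiple of $a(X)=\ev_{\theta(X)}$ satisfies the hypotheses of Lemma \ref{L:mod}, with $C\eps$ in place of $\eps$.

Let $V:\cO\to\cV$ be holomorphic and bounded in $\cN^p\cap L^2$. Apply Lemma \ref{L:mod} to each component of $\mathbf V$, and use \eqref{Berg}. We obtain
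\begin{equation}\label{eval}
V(X,\theta(X))=\tilde V+\rho+h',
\end{equation}
where $\tilde V\in\cV$, the function $h'$ is $\Xi$-valued, and
\begin{equation}\label{evalb}
\begin{aligned}
\eps^c\|\tilde V\|_{\cN^p}+\|\rho\|_{\cT^p}+\|h'\|_{\cH^p}&\lesssim\eps^c\sup_z\|V(z)\|_{\cN^p},\\
\eps\|\tilde V\|_2+\|\rho\|_2+\|h'\|_2&\lesssim\eps\sup_z\|V(z)\|_2 .
\end{aligned}
\end{equation}

We first prove that
\begin{equation}\label{key}
\|\cG^1(R+\bA_\theta h)\|_{\cN^p}\lesssim\|R\|_{\cT^p}+\|h\|_{\cH^p}
\end{equation}
for $R\in L^2$ and $\Xi$-valued $h\in L^2$. Take $V(z)=\cG_z(R+\bA_zh)$. By the hypothesis and Proposition \ref{P:bil}, $\sup_z\|V(z)\|_{\cN^p}$ is bounded by the right side of \eqref{key}. Also $\sup_z\|V(z)\|_2\lesssim\|R\|_2+\|h\|_2$.

For almost every $X$, the identity $\bA_zV(z)=R+\bA_zh$ holds at $X$ for all $z$. So we may substitute $z=\theta(X)$ in it. By \eqref{eval},
\begin{equation}\label{step}
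\bA^1\tilde V=(R+\bA_\theta h)-(R'+\bA_\theta h'),\qquad R'=\bA_\theta\rho-\mathbb E\tilde V .
\end{equation}
From \eqref{evalb} and \eqref{prod},
\begin{align*}
\|R'\|_{\cT^p}+\|h'\|_{\cH^p}&\le C\eps^c\big(\|R\|_{\cT^p}+\|h\|_{\cH^p}\big),\\
\|R'\|_2+\|h'\|_2&\le C\eps\big(\|R\|_2+\|h\|_2\big).
\end{align*}
Fix $\eps$ so that both factors are at most $1/2$. Repeat the construction with $(R',h')$ in place of $(R,h)$, and continue. The series formed by the pairs $\tilde V$ converges in $\cV$, and its $\cN^p$ norm is bounded by the right side of \eqref{key}. The identities \eqref{step} telescope in $L^2$, so the sum of the series is $\cG^1(R+\bA_\theta h)$. This proves \eqref{key}, and with it the theorem for $(P)_p$.

For $(R)_p$ or $(N)_p$, let $U\in L^2$ be a closed pair with $\bA^1U=R\in\cT^p$ and prescribed trace $f\in L^p$. Put $\mathcal M=\|f\|_p+\|R\|_{\cT^p}$. The pair
\[
U(z)=U+\cG_z(R-\bA_zU)
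\]
is holomorphic in $z$, has prescribed trace $f$, and satisfies $\bA_zU(z)=R$. By hypothesis, $\|U(z)\|_{\cN^p}\lesssim\mathcal M$.

Fix $z_0\in K$, apply \eqref{eval} to $V(z)=U(z)-U(z_0)$, and put $U'=U(z_0)+\tilde V$. Then $\|U'\|_{\cN^p}\lesssim\mathcal M$. Moreover $U-U'\in\cV$, and
\[
\bA^1(U-U')=(\bA_\theta\rho-\mathbb EU')+\bA_\theta h' .
\]
By \eqref{key}, $\|U-U'\|_{\cN^p}\lesssim\mathcal M$. Hence $\|U\|_{\cN^p}\lesssim\mathcal M$.
\end{proof}

For the corollaries we use two known facts about $t$-independent elliptic systems, both concerning the case $R=0$.

\begin{enumerate}
\item[(a)] Every Hermitian, block or constant matrix has a neighborhood in $L^\infty(\R^{n-1})$ on which energy solutions satisfy $\|\nabla u\|_{\cN^2}\lesssim\|\nabla_Tu\|_2$ and $\|\nabla u\|_{\cN^2}\lesssim\|\partial_\nu u\|_2$ uniformly \cite[Theorems 2.2, 2.3 and Section 5]{AAM}. For Hermitian matrices the constants come from the Rellich identity and depend only on the dimensions and on ellipticity. By the Lipschitz bound in \cite[Theorem 2.3]{AAM}, the same is true of the size of the neighborhood.
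\item[(b)] For every $t$-independent elliptic system, energy solutions satisfy $\|\nabla u\|_{\cN^2}\approx\|t\partial_t\nabla u\|_{\cT^2}$, with constants depending only on the dimensions and on ellipticity; see \cite{AA} and \cite[Theorem 1.1]{AS}.
\end{enumerate}

The passage to $R\ne0$ is essentially contained in \cite{AA,HMM}. We include a short proof.

\begin{lemma}\label{L:tind}
On the neighborhoods in {\rm(a)}, the problems $(R)_2$ and $(N)_2$ are solvable with uniform constants.
\end{lemma}

\begin{proof}
Extend $R\in L^2\cap\cT^2$ by zero, and let $w$ be the energy solution of $\di A\nabla w=\di R$ on $\R^n$. It suffices to show that $F=\nabla w$ satisfies $\|F\|_{\cN^2}\lesssim\|R\|_{\cT^2}$. Indeed, Lemma \ref{L:dec} then bounds $\nabla_Tw$ and $\partial_\nu w$ in $L^2$, and (a) applies to $u-w$.

Let $R_k=1_{2^k<t\le2^{k+1}}R$ and $r_k=2^{-k/2}\|R_k\|_2$, so that $\sum r_k^2\approx\|R\|_{\cT^2}^2$. Let $F_k=\nabla w_k$ correspond to $R_k$. Then $\|F_k\|_2\lesssim2^{k/2}r_k$. All $t$-derivatives of $w_k$ solve the homogeneous system in $t<2^k$. Caccioppoli's inequality on slabs, applied twice, and Sobolev's inequality in $t$ give
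\[
\|\partial_tF_k(t)\|_{L^2(\R^{n-1})}\lesssim(2^k+|t|)^{-3/2}\,2^{k/2}r_k,\qquad t\le2^{k-1}.
\]
These two bounds show that, on the slab $2^j<t\le2^{j+1}$, both $t(\partial_tF_k)(-t)$ and $F_k(t)-F_k(-t)$ have $L^2(dX/t)$ norm $\lesssim2^{-|j-k|/2}r_k$. By Schur's test,
\[
\|t(\partial_tF)(-t)\|_{\cT^2}+\|F(t)-F(-t)\|_{\cT^2}\lesssim\|R\|_{\cT^2}.
\]
Fact (b), applied in the lower half-space, bounds $F(-t)$ in $\cN^2$. Since $\cT^2\subset\cN^2$, the same bound holds for $F$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{C:tind} and \ref{C:Lip}]
For Corollary \ref{C:tind}, take $A_z=A^0+\sum_jz_jE_j$ with $z$ in a small ball, and note that $[\theta]\le2\|\theta\|_\infty$.

For Corollary \ref{C:Lip}, flattening the graph turns $A$ into $J^T\theta J$, where
\[
J(x)=\begin{pmatrix}1&0\\-\nabla\phi(x)&I\end{pmatrix}\otimes I_N .
\]
Take $A(X,z)=J(x)^TzJ(x)$. Let $K$ be the set of constant Hermitian matrices satisfying \eqref{ell}, and let $\cO$ be a small neighborhood of $K$ among all complex matrices.

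In both cases Lemma \ref{L:tind} and Theorem \ref{T:main} give $(R)_2$ and $(N)_2$. The hypotheses are preserved under taking adjoints, so Corollary \ref{C:Dir} gives the Dirichlet problem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:large}]
By \eqref{moll} and the convexity of $K$, we may assume that $\theta$ is smooth and $\|t\nabla\theta\|_{\cC_*}<\infty$. We construct a positive corrector for $A^1$. Here the flux is the free component, and we identify elements of $\Xi$ with scalars.

Let $S$ be a dyadic cube of side $\ell$, let $S'=S+10\ell e_1$, and put $h=\ell^{-1}\int_t^\infty\eta_{S'}\,ds$. Define
\[
U_S(z)=\cG_z(he_0)=(\nabla w_z,\,A_z\nabla w_z-he_0).
\]
Thus $w_z$ vanishes on $\partial\Omega$ and $-\di A_z\nabla w_z=\ell^{-1}\eta_{S'}$. By Proposition \ref{P:bil} and \eqref{Berg}, $\|\mathbf U_S\|_{\cN^p}\lesssim|S|^{1/p}$. Also $\bA_zU_S(z)=0$ above $10S$.

For $z\in K$ the function $w_z$ is a positive Green potential. The trace $b_S(z)$ is, on $S$, the corresponding average of Poisson kernels. The comparison of the Green function with elliptic measure \cite{CFMS,KKPT} gives, uniformly in $z\in K$,
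\begin{equation}\label{cfms}
\fint_Sb_S(z)\approx1,\qquad w_z\approx t\fint_Qb_S(z)\ \text{ on }W_Q,\quad Q\subset S .
\end{equation}

Fix $z_j\in K$. Apply Lemma \ref{L:cor} to the pairs $\mathbf U_S$, with $\mathfrak l=\re\ev_{z_j}$ and with $\bB(X)$ equal to multiplication by $z\mapsto\bA_z(X)$. We obtain $\fH$-valued functions $\mathbf b^j$ and $\boldsymbol\kappa^j$. Since $\mathbf b^j$ is bounded in $\fH$, there is $r>0$, independent of $z_j$ and $L$, such that $\ev_z\mathbf b^j\gtrsim1$ for $z\in K$ with $|z-z_j|<r$. By \eqref{cfms} and the last assertion of Lemma \ref{L:dec}, the first component of $\ev_z\boldsymbol\kappa^j$ is comparable to $t\ev_z\mathbf b^j$.

Cover $K$ by finitely many balls $B(z_j,r)$, and take a smooth partition of unity $\chi_j\ge0$ on $K$ subordinate to them. Put
\[
a_j=\frac{\chi_j(\theta)}{\ev_\theta\mathbf b^j}\,\ev_\theta,\qquad(W,\sigma)=\sum_ja_j\boldsymbol\kappa^j .
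\]
The functions $a_j$ are bounded, with $\|t\nabla a_j\|_{\cC_*}\lesssim1$. They satisfy $\sum_ja_j\mathbf b^j=1$ and $a_j\bB=\bA_\theta a_j$. The product rule and Lemma \ref{L:cor} therefore give, in the strip $t<L$,
\[
A^1\nabla W=e_0+d\sigma+\gamma,\qquad W\approx t,\qquad(\sigma/t)^\sharp+\|\gamma\|_{\cC}\lesssim1 .
\]
Here $\gamma$ includes the term $(A^1-A_\theta)\nabla W$, and the constants do not depend on $L$.

Let $v$ be a real solution of $\di(A^1)^T\nabla v=0$ with $|v|\le1$. Let $Q$ be a cube, take $L\gg\ell(Q)$, and let $\psi\in C_0^\infty(\Omega)$ be a standard cutoff for $(\delta,\ell(Q))\times Q$. Thus $t|\nabla\psi|\lesssim1$ and $\int\sup_{B_X}|\nabla\psi|\,dX\lesssim|Q|$. Put $\mathcal I=\int\psi^2|\nabla v|^2t$. Testing the equation with $v\psi^2W$ gives
\[
\mathcal I\lesssim\Big|\int\psi^2\,\nabla(v^2)\cdot(e_0+d\sigma+\gamma)\Big|+(\mathcal I|Q|)^{1/2}.
\]
The term with $e_0$ is $O(|Q|)$ after an integration by parts. The term with $d\sigma$ equals $\pm\int d(\psi^2)\wedge d(v^2)\wedge\sigma$. By the Cauchy--Schwarz inequality, this term and the one with $\gamma$ are $O((\mathcal I|Q|)^{1/2})$. Hence $\mathcal I\lesssim|Q|$.

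Letting $\delta\to0$, we obtain $\|t\nabla v\|_{\cC}\lesssim\|v\|_\infty$ for all bounded solutions. By \cite{KKiPT}, this estimate implies that elliptic measure belongs to $A_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
We use the examples of Caffarelli, Fabes and Kenig \cite{CFK}, in the form recalled in \cite{AAAHK}. If a modulus of continuity $\alpha$ satisfies $\int_0^1\alpha^2\,dt/t=\infty$, then there is a real symmetric elliptic matrix $B$ on $\R^2_+$ with singular elliptic measure and $|B(t,x)-B(0,x)|\lesssim\alpha(t)$ for $t<1$.

Define $s=s(t)\ge1$ by $\log(1/t)=\int_1^se^{2\sigma^7}d\sigma$ for $t\le1$, and put $s=1$ for $t>1$. Take $\alpha=e^{-s^7}$. On $(0,1)$ the function $\alpha$ increases, $\alpha/t$ decreases, and $\alpha^2\,dt/t=|ds|$. So such a matrix $B$ exists. With $B_0(x)=B(0,x)$, put
\[
A(X,z)=B_0(x)+1_{s>s_0}\,e^{-s^6(z-1/s)^2}\big(B(X)-B_0(x)\big).
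\]
For $|z|<1$ the last term is $O(e^{4s^6-s^7})$. So for large $s_0$ this is a holomorphic elliptic family.

Let $z$ be real. On a Whitney ball, $s^3(z-1/s)$ varies by a bounded amount. Hence
\[
\|A_z-B_0\|_{\cC_*}^2\lesssim\int_{s_0/2}^\infty e^{-s^6(z-1/s)^2}ds=\int_0^{2/s_0}e^{-y^{-6}(z-y)^2}\frac{dy}{y^2}\lesssim\frac1{s_0},
\]
because the range $y\approx2^{-i}$ contributes $O(2^{2i}2^{-3i})$. By Lemma \ref{L:tind}, $(R)_2$ and $(N)_2$ are solvable for $B_0$. For large $s_0$, Theorem \ref{T:main} applied to the constant family $B_0$ shows that they are solvable for $A_z$, uniformly in real $z$.

Finally, let $\theta=\min(\eps,1/s(t))$. This is a monotone function of $t$ with values in $(0,\eps]$, so $\|\theta\|_\infty+\|\osc\theta\|_{\cC}\lesssim\eps$. But $A_\theta=B$ for all small $t$. Operators that agree near the boundary have mutually absolutely continuous elliptic measures, by the comparison principle \cite{CFMS}. So the elliptic measure of $A_\theta$ is singular.
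\end{proof}

\end{document}
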